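\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\oH}{\overline{H}}
\newcommand{\oL}{\overline{L}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HH}{$(\mathcal{H}_1)$, $(\mathcal{H}_2)$}

\title{A Nonlinear Widder Theorem for Viscous Hamilton-Jacobi Equations in Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B08, 35F21, 35L65, 37J51, 60J50, 93E20}
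\keywords{entire solution, Hamilton-Jacobi equations, viscous conservation laws, Mather measure}

\begin{document}

\begin{abstract}
We classify the Lipschitz entire solutions of $u_t-\Delta u+H(x,Du)=0$ in every dimension, for periodic Tonelli Hamiltonians of power growth. Up to constants, they are in bijection with the compactly supported probability measures on $\R^n$. The measure is the distribution of the Mather measure reached by the minimizing process. As consequences, we find all solutions of the ergodic problem in $\R^n$ at every energy level, and all bounded entire solutions of viscous scalar conservation laws on the line with $f''>0$. An exact exponential formula with a solution-dependent index, together with a localization of the minimizers, takes the place of the Hopf--Cole transform.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $H(x,p):\R^n\times\R^n\to\R$ be periodic in $x$ and convex in $p$. Our goal is to describe the entire solutions of
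\begin{equation}\label{eq:HJ}
u_t-\Delta u+H(x,Du)=0\quad\text{in }\R^n\times\R,
\end{equation}
and the solutions of the ergodic problem
\begin{equation}\label{eq:E}
-\Delta u+H(x,Du)=c\quad\text{in }\R^n .
\end{equation}
No periodicity is imposed on $u$. If $H=|p|^2$, then $e^{-u}$ solves the heat equation, and Widder's theorem \cite{Wi} gives
\begin{equation}\label{eq:Widder}
u(x,t)=-\log\int_{\R^n}e^{-P\cdot x+|P|^2t}\,d\nu(P)
\end{equation}
for a unique positive measure $\nu$. This argument depends on the Hopf--Cole transform, and it does not apply even to $H(p)=p_1^2+2p_2^2$.

The question is already of interest when $n=1$ and $H=f(p)$. Then $\rho=u_x$ solves
\begin{equation}\label{eq:CL}
\rho_t+f(\rho)_x=\rho_{xx}.
\end{equation}
The bounded entire solutions of \eqref{eq:CL} make up the $\omega$-limit sets of the Cauchy problem. Gallay and Scheel \cite{GS} studied these sets. Their parametrization of entire solutions by probability measures is restricted to the Burgers flux, and the case of a general convex flux was left open. We settle it, along with its counterpart in all dimensions and in periodic media.

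Our method has parallels with the work of Tu and Zhang \cite{TZ} on vanishing discount limits in $\R^n$. They use a difference quotient of the nonlinearity, evaluated along the solution, as a discount index. This yields an exponential formula without remainder. They then confine the minimizers to a region where the solution can be compared with a simpler one, and identify the limit by measures built on those minimizers. We work with a difference quotient in $p$ instead of $u$, and with minimizers that are random and may escape to infinity.

\subsection{Setting}
We make the following assumptions.
\begin{itemize}
\item[$(\mathcal H_1)$] $H\in C^\infty(\R^n\times\R^n)$ is $\Z^n$-periodic in $x$, and $D^2_pH(x,p)$ is positive definite for all $(x,p)$.
\item[$(\mathcal H_2)$] There are $m>1$ and $C>0$ such that
\[
C^{-1}|p|^m-C\le H(x,p),\qquad |D_xH(x,p)|\le C(1+|p|^m),\qquad |D_pH(x,p)|\le C(1+|p|^{m-1}).
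\]
\end{itemize}
Let $\cS$ be the set of classical solutions of the equation in \eqref{eq:HJ} on $\R^n\times(-\infty,0]$ such that $Du$ is bounded and $u(0,0)=0$. Each $u\in\cS$ is the value function of a stochastic control problem running backward in time. The \emph{minimizing process} issued from the origin is
\begin{equation}\label{eq:X}
dX_s=-D_pH\big(X_s,Du(X_s,-s)\big)\,ds+\sqrt2\,dW_s,\qquad X_0=0,\quad s\ge0,
\end{equation}
where $W$ is a standard Brownian motion. For $P\in\R^n$, we write $\oH(P)$ for the effective Hamiltonian and $\mu_P$ for the stochastic Mather measure on $\T^n\times\R^n$ (see Section \ref{sec:prelim}). The set of Borel probability measures on $K$ is denoted by $\cP(K)$.

\subsection{Main Results}
Measures carry the weak topology, and solutions that of locally uniform convergence.

\begin{thm}\label{thm:main}
Assume \HH.
\begin{itemize}
\item[(i)] For each $u\in\cS$ there is a bounded random vector $P_\infty$ such that, almost surely as $T\to\infty$,
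\[
\frac{X_T}{T}\to-D\oH(P_\infty),\qquad
\frac1T\int_0^T\phi\big(X_s,Du(X_s,-s)\big)\,ds\to\int\phi\,d\mu_{P_\infty}\quad\text{for all }\phi\in C(\T^n\times\R^n).
\]
We denote the law of $P_\infty$ by $\nu_u$.
\item[(ii)] The map $u\mapsto\nu_u$ is a bijection from $\cS$ onto the set of compactly supported probability measures on $\R^n$. Its inverse is continuous on $\cP(K)$ for every compact $K$. Each $u\in\cS$ extends uniquely to a solution of \eqref{eq:HJ} with bounded gradient.
\item[(iii)] Let $z\in\Z^n$ and $h,\beta\in\R$. This extension satisfies $u(x+z,t+h)\equiv u(x,t)+\beta$ if and only if $P\cdot z-\oH(P)h=\beta$ for all $P\in\supp\nu_u$.
\end{itemize}
\end{thm}

For $H=|p|^2$, the measure $\nu_u$ is the one in \eqref{eq:Widder}. In the stationary case, no growth condition on the solution is needed.

\begin{thm}\label{thm:stationary}
Assume \HH, and let $c\in\R$. The map $u\mapsto\nu_{u-ct}$ is a bijection from the set of all solutions $u\in C^2(\R^n)$ of \eqref{eq:E} with $u(0)=0$ onto $\cP(\{\oH=c\})$.
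\end{thm}

\begin{cor}\label{cor:CL}
Let $H\in C^\infty(\R^n)$ be independent of $x$, with $D^2H>0$, and let $K\subset\R^n$ be compact and convex. Then $\{u\in\cS:Du\in K\}$ is homeomorphic to $\cP(K)$. In particular, if $f\in C^\infty(\R)$ and $f''>0$, the set of entire solutions of \eqref{eq:CL} with values in $[\rho_-,\rho_+]$ is homeomorphic to $\cP([\rho_-,\rho_+])$.
\end{cor}

The main difficulty is injectivity. We show that, at most scales, $X_s$ is within distance $O(\sqrt s)$ of a random ray. In that region $u$ differs from a planar solution by a function of bounded oscillation (Proposition \ref{prop:local}). When two solutions have the same measure, their minimizers can be coupled so that they follow the same ray. The difference of the solutions then has finite energy along the minimizers, and a second use of the localization shows that this energy vanishes.

\begin{rmk}
By Theorem \ref{thm:main}\,(i), the analogues of the discounted measures of \cite{DFIZ,TZ} converge:
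\[
\lim_{\lambda\to0^+}\lambda\,\E\int_0^\infty e^{-\lambda s}\phi\big(X_s,Du(X_s,-s)\big)\,ds=\int_{\R^n}\Big(\int\phi\,d\mu_P\Big)\,d\nu_u(P).
\]
\end{rmk}

\subsection{Discussion on the Assumptions}
Examples are $H=(1+|p|^2)^{m/2}+V(x)$ with $m>1$, and $H=G(x)p\cdot p+b(x)\cdot p+V(x)$ with $G$ positive definite, all coefficients being smooth and periodic. Some strict convexity is necessary: for $H=0$, every element of $\cS$ is linear. The pure power $|p|^m$ with $m\ne2$ violates $(\mathcal H_1)$ at $p=0$ and is not covered.

By Lemma \ref{lem:reg}, boundedness of $Du$ is equivalent to boundedness of $u_t$. In \eqref{eq:Widder} it corresponds to compactness of $\supp\nu$. We do not classify time-dependent solutions with unbounded gradient.

\subsection{Literature Review}
When $H=\gamma|p|^2+b(x)\cdot p+V(x)$ with $\gamma$ constant, the classification reduces to the representation of positive solutions of linear periodic equations; see \cite{Ag,Pk} in the elliptic case and \cite{Pc,Wi} in the parabolic case. The Burgers case in \cite{GS} is of this type. These are the closest earlier results, and we know of no classification beyond the Hopf--Cole class.

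For other nonlinearities, particular entire solutions are known, such as interacting viscous shocks \cite{Se} and standing shocks in periodic media \cite{Da}. There are also Liouville theorems for $H=|p|^m$ \cite{CS,Li}. The works \cite{Ic,KS} relate the critical level of \eqref{eq:E} to recurrence of the minimizing process, in nonperiodic settings. First-order equations have representation formulas of min-plus type \cite{IM}. For the Fisher--KPP equation, nonlinear mixtures of fronts were built in \cite{HN}, and their density among entire solutions was recently proved in \cite{GWZ}. That theory relies on the linearization at an unstable state, which is not available here.

The localization in \cite{TZ} develops that of \cite{IS}. We borrow several ideas from the literature. Stochastic Mather measures are due to Gomes \cite{Go}. Proposition \ref{prop:Harnack} combines the heat kernel bounds of Norris \cite{No} with a standard iteration from the theory of Moser \cite{Mo}. Proposition \ref{prop:confine} uses the method of mixtures \cite{Ro}. Identifying a boundary through approximation by rays is in the spirit of Kaimanovich \cite{Ka}. The monotonicity inequality \eqref{eq:mono} and the maximization in Section \ref{sec:exist} are modelled on duality in optimal transport \cite{AHA,MT}.

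\subsection{Organization of the paper}
Section \ref{sec:prelim} recalls the cell problem and fixes notation. Section \ref{sec:exp} derives the exponential formula and a Harnack inequality valid at all scales. In Section \ref{sec:local} we localize the minimizers and prove Theorem \ref{thm:main}\,(i). Section \ref{sec:select} shows that $\nu_u$ determines $u$. Section \ref{sec:exist} constructs the solution with a given measure and completes the proofs. Gradient bounds and heat kernel bounds are collected in the Appendix.

\section{Notations, Definitions, and Preliminaries for the Cell Problem}\label{sec:prelim}

\subsection{The cell problem and Mather measures}
Under \HH, it is classical (see \cite{BS,Go}) that for each $P\in\R^n$ there are a unique constant $\oH(P)$ and a unique $\chi_P\in C^\infty(\T^n)$ with
\begin{equation}\label{eq:cell}
-\Delta\chi_P+H(x,P+D\chi_P)=\oH(P),\qquad\chi_P(0)=0.
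\end{equation}
Put $b_P=-D_pH(x,P+D\chi_P)$. Let $\sigma_P$ be the invariant probability measure of $\Delta+b_P\cdot D$ on $\T^n$; it has a smooth positive density. The \emph{Mather measure} $\mu_P$ is the image of $\sigma_P$ under $x\mapsto(x,P+D\chi_P(x))$.

\begin{lem}\label{lem:cell}
Assume \HH. Then $\oH(P)$, $\chi_P$ and $\sigma_P$ depend smoothly on $P$. The function $\oH$ is superlinear, $D^2\oH>0$, and $D\oH(P)=-\int b_P\,d\sigma_P$.
\end{lem}

\begin{proof}
Smoothness follows from the implicit function theorem and the Fredholm alternative. Differentiate \eqref{eq:cell} once and twice in $P$, in a direction $e\neq0$, and integrate against $\sigma_P$. Writing $\chi'=e\cdot D_P\chi_P$, we get the formula for $D\oH$ and
\[
D^2\oH(P)e\cdot e=\int_{\T^n}D_p^2H(x,P+D\chi_P)(e+D\chi')\cdot(e+D\chi')\,d\sigma_P .
\]
This is positive because $e+D\chi'$ has Lebesgue mean $e$. Integrating \eqref{eq:cell} in $dx$ and using Jensen's inequality gives $\oH(P)\ge C^{-1}|P|^m-C$.
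\end{proof}

Hence $\oL(v)=\sup_P\big(P\cdot v-\oH(P)\big)$ is smooth, $D^2\oL>0$, and $D\oL=(D\oH)^{-1}$.

\subsection{Time reversal and constants}
We identify $u\in\cS$ with $U(x,s)=u(x,-s)$, $s\ge0$, which solves
\begin{equation}\label{eq:rev}
U_s+\Delta U=H(x,DU).
\end{equation}
The \emph{planar solutions} of \eqref{eq:rev} are
\[
\ell_P(x,s)=P\cdot x+\chi_P(x)+\oH(P)s .
\]
Let $b_U=-D_pH(x,DU)$. We write $\Q^U_{x,s}$ for the law of the solution of $dX=b_U\,dr+\sqrt2\,dW$ started from $x$ at time $s$, and $\E^U_{x,s}$ for its expectation. Relative entropy is denoted by $\Ent(\cdot\,|\,\cdot)$.

Let $\cS_M=\{U\in\cS:|DU|\le M\}$. By Lemma \ref{lem:reg}, this set is compact and its elements are uniformly Lipschitz in $(x,s)$. In Sections \ref{sec:exp}--\ref{sec:select} we fix $M$ and set
\[
V=1+\max_{x,\,|p|\le M}|D_pH(x,p)|,\qquad K_0=D\oL\big(\overline B_V(0)\big),\qquad K_1=K_0+\overline B_1(0).
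\]
We choose $M'\ge M$ such that $\ell_P\in\cS_{M'}$ for all $P\in K_1$, and then $0<a\le A$ such that
\[
2aI\le D_p^2H(x,p)\le2AI\qquad\text{for }|p|\le M'.
\]
In those sections, $C$ and $c$ denote positive constants depending only on $H$ and $M$.

\section{The exponential formula}\label{sec:exp}

\subsection{The index of a pair of solutions}

\begin{defn}
For $U,\widetilde U\in\cS_{M'}$ and $\psi=\widetilde U-U$, the index of the pair is
\[
\kappa=\begin{cases}
\dfrac{H(x,D\widetilde U)-H(x,DU)-D_pH(x,DU)\cdot D\psi}{|D\psi|^2}&\text{if }D\psi\ne0,\\[2mm]
a&\text{if }D\psi=0.
\end{cases}
\]
\end{defn}
By Taylor's formula, $a\le\kappa\le A$. In the Hopf--Cole case $\kappa$ can be taken constant.

\begin{prop}\label{prop:exp}
Assume \HH. Let $U,\widetilde U\in\cS_{M'}$, $\psi=\widetilde U-U$ and $0\le s<T$. Under $\Q^U_{x,s}$,
\begin{equation}\label{eq:Ito}
\psi(X_T,T)-\psi(x,s)=\int_s^T\kappa|D\psi|^2\,dr+\sqrt2\int_s^TD\psi\cdot dW_r,
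\end{equation}
where the integrands are evaluated at $(X_r,r)$. For every $\gamma\in\R$,
\begin{equation}\label{eq:exp}
e^{-\gamma\psi(x,s)}=\E^U_{x,s}\Big[\exp\Big(\gamma\int_s^T(\kappa-\gamma)|D\psi|^2\,dr\Big)e^{-\gamma\psi(X_T,T)}\Big].
\end{equation}
Consequently,
\begin{equation}\label{eq:twosided}
\E^U_{x,s}e^{-a\psi(X_T,T)}\le e^{-a\psi(x,s)},\qquad e^{-A\psi(x,s)}\le\E^U_{x,s}e^{-A\psi(X_T,T)},
\end{equation}
and, for the laws restricted to the time interval $[s,T]$,
\begin{equation}\label{eq:energy}
\frac{a}{A^2}\Ent\big(\Q^U_{x,s}\,\big|\,\Q^{\widetilde U}_{x,s}\big)\le a\,\E^U_{x,s}\int_s^T|D\psi|^2\,dr\le\E^U_{x,s}\psi(X_T,T)-\psi(x,s).
\end{equation}
\end{prop}

\begin{proof}
Subtracting the two equations gives $\psi_s+\Delta\psi+b_U\cdot D\psi=\kappa|D\psi|^2$, so \eqref{eq:Ito} is It\^o's formula. Since $D\psi$ is bounded, $\exp\big(-\sqrt2\gamma\int D\psi\cdot dW-\gamma^2\int|D\psi|^2dr\big)$ has mean one. By \eqref{eq:Ito}, this is \eqref{eq:exp}. The weight in \eqref{eq:exp} is at least $1$ for $\gamma=a$ and at most $1$ for $\gamma=A$, which gives \eqref{eq:twosided}.

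By Girsanov's theorem, the entropy equals $\frac14\E^U_{x,s}\int_s^T|b_U-b_{\widetilde U}|^2dr$, and $|b_U-b_{\widetilde U}|\le2A|D\psi|$. This proves the first inequality in \eqref{eq:energy}. The second follows by taking expectations in \eqref{eq:Ito}.
\end{proof}

\subsection{A Harnack inequality at all scales}

\begin{prop}\label{prop:Harnack}
Assume \HH. Let $U\in\cS_M$, $P\in K_0$, $v=D\oH(P)$ and $w=U-\ell_P$. For $x,y\in\R^n$, $s\ge0$ and $\tau>0$,
\begin{equation}\label{eq:Harnack}
w(x,s)\le w(y,s+\tau)+C\Big(1+\frac{|y-x+\tau v|^2}{\tau}\Big).
\end{equation}
In particular,
\begin{equation}\label{eq:cone}
U(-\tau v,\tau)\ge-\tau\oL(v)-C\qquad\text{for all }|v|\le V,\ \tau>0.
\end{equation}
\end{prop}

\begin{proof}
For $z\in\R^n$ and $r\in[0,2]$, set
\[
F(z,r)=\exp\Big(-a\big[w(x-r\tau v+\sqrt\tau z,\,s+r\tau)-w(x,s)\big]\Big),\qquad q=A/a\ge1 .
\]
We apply \eqref{eq:twosided} to the pair $(\ell_P,U)$. The underlying process has the periodic drift $b_P$, so its transition density satisfies \eqref{eq:Gauss}, with one constant $\Lambda\ge1$ for all $P\in K_0$. The two inequalities give
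\begin{align}
&\int_{\R^n}F(z,r)e^{-\Lambda|z|^2}dz\le C&&\text{for }1\le r\le2,\label{eq:H1}\\
&F(z,r)^q\le C\varepsilon^{-n/2}\int_{\R^n}e^{-|z-z'|^2/(\Lambda\varepsilon)}F(z',r+\varepsilon)^q\,dz'&&\text{for }1\le r<r+\varepsilon\le2.\label{eq:H2}
\end{align}
Let $N(r)=\sup_zF(z,r)e^{-2\Lambda|z|^2}$. Since $w$ is Lipschitz, $N$ is bounded on $[1,2]$, by a constant that may depend on $\tau$. We have
\[
F(z',r+\varepsilon)^q\le N(r+\varepsilon)^{q-1}e^{(2q-1)\Lambda|z'|^2}\cdot F(z',r+\varepsilon)e^{-\Lambda|z'|^2},
\]
and $(2q-1)|z'|^2\le2q|z|^2+4q^2|z-z'|^2$. Thus, for $\varepsilon\le\varepsilon_0:=(2q\Lambda)^{-2}$, \eqref{eq:H1} and \eqref{eq:H2} imply
\[
N(r)^q\le C\varepsilon^{-n/2}N(r+\varepsilon)^{q-1}.
\]
Take $r_0=1$ and $r_{k+1}=r_k+2^{-k-1}\varepsilon_0$. Then $\log N(r_k)\le C(k+1)+(1-1/q)\log N(r_{k+1})$. Iterating and using the boundedness of $N$, we find
\[
\log N(1)\le C\sum_{k\ge0}(k+1)(1-1/q)^k\le C .
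\]
This is \eqref{eq:Harnack}. For \eqref{eq:cone}, take $P=D\oL(v)$, $(x,s)=(0,0)$ and $y=-\tau v$, and note that $\ell_P(-\tau v,\tau)=-\tau\oL(v)+\chi_P(-\tau v)$.
\end{proof}

\section{Localization with planar solutions}\label{sec:local}

\subsection{Confinement of the minimizers}
Fix $U\in\cS_M$, and let $X$ have law $\Q^U_{0,0}$. For $j\ge0$, put $\tau_j=2^j$ and $s_j=2^j-1$, so that $s_{j+1}-s_j=\tau_j$. We define the mean velocities and their truncations by
\[
\xi_j=\frac{X_{s_j}-X_{s_{j+1}}}{\tau_j},\qquad v_j=\xi_j\mathbf 1_{\{|\xi_j|\le V\}},\qquad v_{-1}=0,\qquad P_j=D\oL(v_j)\in K_0 .
\]
The change of velocity and the excess of $U$ on the $j$-th interval are
\[
\delta_j=\tau_j|v_j-v_{j-1}|^2,\qquad\theta_j=U(X_{s_{j+1}},s_{j+1})-U(X_{s_j},s_j)+\tau_j\oL(v_j).
\]
Let $\eta=\sum_{j\ge0}\tau_j|\xi_j-v_j|$ be the total truncation error. Since $|b_U|\le V-1$, the event $|\xi_j|>V$ forces $\sqrt2|W_{s_{j+1}}-W_{s_j}|>\tau_j$, and on it $\tau_j|\xi_j|\le\sqrt2V|W_{s_{j+1}}-W_{s_j}|$. Gaussian tail bounds therefore give $\E\eta^2\le C$.

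\begin{prop}\label{prop:confine}
Assume \HH. The sequence $v_j$ converges almost surely to a limit $v_\infty$, and
\begin{equation}\label{eq:rate}
\E|v_j-v_\infty|^2\le C(j+1)/\tau_j .
\end{equation}
With $d_j=\tau_j^{-1/2}|X_{s_j}+s_jv_\infty|$, we have
\begin{equation}\label{eq:sum}
\sum_{j=0}^{J-1}\E\big(\delta_j+\theta_j^++d_j^2\big)\le CJ\qquad\text{for all }J\ge1 .
\end{equation}
Moreover, almost surely,
\begin{equation}\label{eq:action}
\limsup_{J\to\infty}U(X_{s_J},s_J)/s_J\le-\oL(v_\infty).
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1: an upper bound for $\theta_j$.} Let
\[
Z_j=\int_{K_1}\exp\Big(a\big[(U-\ell_P)(X_{s_{j+1}},s_{j+1})-(U-\ell_P)(X_{s_j},s_j)\big]\Big)\frac{\tau_j^{n/2}\,dP}{(1+\tau_j|P-P_{j-1}|^2)^n}.
\]
The vector $P_{j-1}$ is determined by the path up to time $s_j$. Conditioning on this path and using the first inequality of \eqref{eq:twosided} with $\psi=\ell_P-U$, we get $\E Z_j\le C$.

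Suppose $|\xi_j|\le V$. The function $P\mapsto\oH(P)-P\cdot v_j$ attains its minimum $-\oL(v_j)$ at $P_j$. Hence, for $|P-P_j|\le\tau_j^{-1/2}$,
\[
\ell_P(X_{s_{j+1}},s_{j+1})-\ell_P(X_{s_j},s_j)\le-\tau_j\oL(v_j)+C,\qquad1+\tau_j|P-P_{j-1}|^2\le C(1+\delta_j).
\]
Restricting the integral to this ball gives $Z_j\ge c\,e^{a\theta_j}(1+\delta_j)^{-n}$, so $a\theta_j^+\le C+n\log(1+\delta_j)+Z_j$. If instead $|\xi_j|>V$, then $\theta_j\le C\tau_j|\xi_j|\le C\eta$, because $U$ is Lipschitz. Altogether,
\begin{equation}\label{eq:upper}
\E\theta_j^+\le C+C\,\E\log(1+\delta_j).
\end{equation}

{\bf Step 2: a lower bound for $\sum\theta_j$.} By definition,
\begin{equation}\label{eq:telescope}
\sum_{j<J}\theta_j=U(X_{s_J},s_J)+\sum_{j<J}\tau_j\oL(v_j).
\end{equation}
Let $\bar v=s_J^{-1}\sum_{j<J}\tau_jv_j$. Then $|\bar v|\le V$ and $|X_{s_J}+s_J\bar v|\le\eta$. By \eqref{eq:cone} and the uniform convexity of $\oL$ on $\overline B_V(0)$,
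\[
\sum_{j<J}\theta_j\ge-C-M\eta+\sum_{j<J}\tau_j\big(\oL(v_j)-\oL(\bar v)\big)\ge-C-M\eta+c\sum_{j<J}\tau_j|v_j-\bar v|^2 .
\]
Also $\sum_{j<J}\delta_j\le V^2+6\sum_{j<J}\tau_j|v_j-\bar v|^2$. Together with \eqref{eq:upper}, this yields
\[
\sum_{j<J}\E\delta_j\le CJ+C\sum_{j<J}\E\log(1+\delta_j).
\]
Each $\delta_j$ is a bounded random variable, and $C\log(1+\delta)\le\delta/2+C'$. We conclude that $\sum_{j<J}\E(\delta_j+\theta_j^+)\le CJ$.

{\bf Step 3: conclusion.} In particular $\E|v_j-v_{j-1}|^2\le C(j+1)/\tau_j$. Summing the $L^2$ norms gives almost sure convergence and \eqref{eq:rate}. Next,
\[
|X_{s_j}+s_jv_\infty|\le\eta+\sum_{i<j}\tau_i\sum_{k>i}\tau_k^{-1/2}\delta_k^{1/2}\le\eta+\tau_j^{1/2}\sum_{k\ge1}2^{-|j-k|/2}\delta_k^{1/2}.
\]
By the Cauchy--Schwarz inequality, $d_j^2\le C\eta^2+C\sum_k2^{-|j-k|/2}\delta_k$. Hence
\[
\sum_{j<J}\E d_j^2\le CJ+C\sum_{k<J}\E\delta_k+C\sum_{k\ge J}2^{-(k-J)/2}(k+1)\le CJ,
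\]
which completes \eqref{eq:sum}. Finally, the expectations of $s_J^{-1}\sum_{j<J}\theta_j^+$ are summable in $J$, so these variables tend to $0$ almost surely. Dividing \eqref{eq:telescope} by $s_J$ gives \eqref{eq:action}.
\end{proof}

We now define
\[
P_\infty=D\oL(v_\infty)\in K_0,\qquad Y_j=1+\eta+\sum_{i=j-1}^{j+2}\big(d_i^2+\theta_i^+\big)\quad(j\ge1).
\]
By \eqref{eq:sum},
\begin{equation}\label{eq:Y}
\sum_{j=1}^J\E Y_j\le CJ .
\end{equation}

\begin{prop}[Localization]\label{prop:local}
Assume \HH, and let $w=U-\ell_{P_\infty}$. Almost surely, for all $j\ge1$, $s\in[s_j,s_{j+1}]$ and $y\in\R^n$,
\begin{equation}\label{eq:local}
\big|w(y,s)-w(X_{s_j},s_j)\big|\le C\Big(Y_j+\frac{|y+sv_\infty|^2}{\tau_j}\Big).
\end{equation}
\end{prop}

\begin{proof}
Put $w_i=w(X_{s_i},s_i)$. Since $\oL(v_i)+\oH(P_\infty)\ge P_\infty\cdot v_i$,
\[
w_{i+1}-w_i\le\theta_i-\tau_i\big(\oL(v_i)+\oH(P_\infty)-P_\infty\cdot\xi_i\big)+C\le\theta_i^++C\eta+C .
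\]
Thus $w_{j+2}\le w_{j-1}+CY_j$. Inequality \eqref{eq:Harnack} is deterministic and holds for all $P\in K_0$, so we may use it with $P=P_\infty$. We apply it from $(X_{s_{j-1}},s_{j-1})$ to $(y,s)$, and from $(y,s)$ to $(X_{s_{j+2}},s_{j+2})$. Both time gaps lie in $[\tau_j/2,3\tau_j]$. With $e=Y_j+|y+sv_\infty|^2/\tau_j$, we obtain
\[
w_{j-1}-Ce\le w(y,s)\le w_{j+2}+Ce .
\]
So $|w(y,s)-w_{j-1}|\le Ce$. The choice $(y,s)=(X_{s_j},s_j)$ gives $|w_j-w_{j-1}|\le CY_j$, and \eqref{eq:local} follows.
\end{proof}

\subsection{Mather measures of the minimizers}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(i)]
By density, it suffices to treat a fixed smooth $\phi$. Let $\bar\phi(P)=\int\phi\,d\mu_P$, and let $g_P\in C^\infty(\T^n)$ solve
\[
\Delta g_P+b_P\cdot Dg_P=\phi(x,D\ell_P)-\bar\phi(P),\qquad g_P(0)=0 .
\]
These functions are bounded in $C^1$ for $P\in K_0$. In this proof the constants may depend on $\phi$.

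On $[s_j,s_{j+1}]$ we take $P=P_{j-1}$, which is known at time $s_j$. By \eqref{eq:energy} with $\psi=\ell_P-U$, followed by \eqref{eq:Harnack} and \eqref{eq:sum},
\[
\E\int_{s_j}^{s_{j+1}}|DU-D\ell_P|^2\,dr\le C\big(1+\tau_j\E|\xi_j-v_{j-1}|^2\big)\le C(j+1).
\]
It\^o's formula for $g_P(X_r)$ shows that, for $s\in[s_j,s_{j+1}]$,
\[
\Big|\int_{s_j}^s\big(\phi(X_r,DU)-\bar\phi(P)\big)dr\Big|\le C+C\int_{s_j}^{s_{j+1}}|DU-D\ell_P|\,dr+\sqrt2\,\Big|\int_{s_j}^sDg_P\cdot dW_r\Big| .
\]
Let $R_j$ be the supremum of the left side over $s$. The inequalities of Cauchy--Schwarz and Doob give $\E R_j\le C\sqrt{(j+1)\tau_j}$. Hence $\sum_j\E R_j/\tau_j<\infty$, and $R_j/\tau_j\to0$ almost surely. Since $\bar\phi(P_{j-1})\to\bar\phi(P_\infty)$, the time averages of $\phi$ converge to $\bar\phi(P_\infty)$.

Taking for $\phi$ the components of $D_pH$, and using \eqref{eq:X} and Lemma \ref{lem:cell}, we get $X_T/T\to-D\oH(P_\infty)=-v_\infty$.
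\end{proof}

\begin{lem}\label{lem:cont}
Assume \HH. The map $U\mapsto\nu_U$ is continuous on $\cS_M$.
\end{lem}

\begin{proof}
Let $U_k\to U$ in $\cS_M$. By \eqref{eq:energy} and dominated convergence, $\Ent(\Q^U_{0,0}\,|\,\Q^{U_k}_{0,0})\to0$ on each bounded time interval. By Pinsker's inequality, for each $j$ the law of $v_j$ under $\Q^{U_k}_{0,0}$ converges to its law under $\Q^U_{0,0}$. Since \eqref{eq:rate} is uniform on $\cS_M$, the laws of $v_\infty$ converge weakly, and so do those of $P_\infty$.
\end{proof}

\section{Selection principle}\label{sec:select}

\begin{prop}\label{prop:unique}
Assume \HH. If $U^1,U^2\in\cS_M$ and $\nu_{U^1}=\nu_{U^2}$, then $U^1=U^2$.
\end{prop}

\begin{proof}
Disintegrate $\Q^{U^1}_{0,0}$ and $\Q^{U^2}_{0,0}$ with respect to $P_\infty$, and glue them along the common law of this variable. We obtain processes $X^1,X^2$ on one probability space, with laws $\Q^{U^1}_{0,0},\Q^{U^2}_{0,0}$, which have the same $P_\infty$ and $v_\infty$. Martingale and Markov properties will only be used for each process separately.

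Let $Y_j$ now denote the sum of the variables $Y_j$ of the two processes. By \eqref{eq:Y}, there is an infinite set $\mathcal J\subset\mathbb N$ on which $\E Y_j\le C$. Set
\[
w^i=U^i-\ell_{P_\infty},\qquad\psi=U^2-U^1=w^2-w^1,\qquad\Psi^i_s=\psi(X^i_s,s),
\]
and
\[
I(T)=\sum_{i=1}^2\E\int_0^T|D\psi(X_s^i,s)|^2\,ds .
\]
Adding \eqref{eq:energy} for the pairs $(U^1,U^2)$ and $(U^2,U^1)$ gives
\begin{equation}\label{eq:mono}
aI(T)\le\E\big(\Psi^1_T-\Psi^2_T\big).
\end{equation}

{\bf Step 1: the energy is finite.} We have $|X^i_{s_j}+s_jv_\infty|^2\le\tau_jY_j$. Apply \eqref{eq:local} at $s=s_j$, to $w^1$ with $y=X^2_{s_j}$ and to $w^2$ with $y=X^1_{s_j}$. This gives $|\Psi^1_{s_j}-\Psi^2_{s_j}|\le CY_j$. Letting $j\to\infty$ in $\mathcal J$, we deduce from \eqref{eq:mono} that $I(\infty)<\infty$.

In the decomposition \eqref{eq:Ito} of $\Psi^1$, and in that of $-\Psi^2$, the drift term therefore converges in $L^1$ and the martingale converges in $L^2$. So $\Psi^i_s$ has a limit $\Psi^i_\infty$ in $L^1$.

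{\bf Step 2: the two limits agree.} Fix $\varepsilon>0$ and $R\ge1$. Consider the random sets and numbers
\[
E^i_j=\big\{y:|\psi(y,s_{j+1})-\Psi^i_{s_j}|>\varepsilon\big\},\qquad\pi^i_j=\Q^{U^i}_{X^i_{s_j},s_j}\big(X_{s_{j+1}}\in E^i_j\big).
\]
By the Markov property and Step 1,
\begin{equation}\label{eq:pi}
\E\pi^i_j=\mathbb P\big(|\Psi^i_{s_{j+1}}-\Psi^i_{s_j}|>\varepsilon\big)\to0 .
\end{equation}
We claim that there is $\pi_R\in(0,1)$, independent of $j$, such that almost surely
\begin{equation}\label{eq:claim}
Y_j\le R\ \text{ and }\ \pi^1_j,\pi^2_j\le\pi_R\qquad\Longrightarrow\qquad|\Psi^1_{s_j}-\Psi^2_{s_j}|\le2\varepsilon .
\end{equation}
Fix an outcome satisfying the conditions on the left. Then $P=P_\infty$, $v=v_\infty$, $x_i=X^i_{s_j}$, $w^i$ and $E^i_j$ are deterministic, and $|x_i+s_jv|^2\le R\tau_j$. Start the diffusion with periodic drift $b_P$ from $(x_i,s_j)$. By \eqref{eq:local} and the upper bound in \eqref{eq:Gauss},
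\[
\E^{\ell_P}_{x_i,s_j}w^i(X_{s_{j+1}},s_{j+1})-w^i(x_i,s_j)\le CR+\frac C{\tau_j}\E^{\ell_P}_{x_i,s_j}|X_{s_{j+1}}+s_{j+1}v|^2\le CR .
\]
By \eqref{eq:energy} for the pair $(\ell_P,U^i)$, it follows that $\Ent(\Q^{\ell_P}_{x_i,s_j}\,|\,\Q^{U^i}_{x_i,s_j})\le CR$ on $[s_j,s_{j+1}]$. The elementary inequality $Q(E)\log(1/Q'(E))\le\Ent(Q\,|\,Q')+\log2$ then gives
\[
\int_{E^i_j}\Gamma_P(\tau_j,x_i,y)\,dy\le\frac{CR}{\log(1/\pi_R)},
\]
where $\Gamma_P$ is the transition density in \eqref{eq:Gauss}. Let $B$ be the ball of radius $\sqrt{\tau_j}$ centered at $-s_{j+1}v$. The lower bound in \eqref{eq:Gauss} shows that $\Gamma_P(\tau_j,x_i,\cdot)\ge e^{-CR}/|B|$ on $B$. Hence
\[
\frac{|E^i_j\cap B|}{|B|}\le\frac{CRe^{CR}}{\log(1/\pi_R)}<\frac12,\qquad i=1,2,
\]
provided $\pi_R$ is small enough. So some $y\in B$ lies outside $E^1_j\cup E^2_j$. Both $\Psi^1_{s_j}$ and $\Psi^2_{s_j}$ are within $\varepsilon$ of $\psi(y,s_{j+1})$, which proves \eqref{eq:claim}.

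From \eqref{eq:pi}, \eqref{eq:claim} and Markov's inequality,
\[
\limsup_{j\to\infty,\ j\in\mathcal J}\mathbb P\big(|\Psi^1_{s_j}-\Psi^2_{s_j}|>2\varepsilon\big)\le C/R .
\]
Since $R$ and $\varepsilon$ are arbitrary, $\Psi^1_\infty=\Psi^2_\infty$ almost surely.

{\bf Step 3: conclusion.} Letting $T\to\infty$ in \eqref{eq:mono} gives $I(\infty)=0$. For $s>0$, the law of $X^1_s$ is equivalent to Lebesgue measure, by Girsanov's theorem. Thus $D\psi\equiv0$. Then \eqref{eq:rev} gives $\psi_s\equiv0$, and $\psi\equiv\psi(0,0)=0$.
\end{proof}

\section{The solution with a prescribed measure}\label{sec:exist}

For a solution $U$ with bounded gradient, we write $\nu_U$ for the measure of $U-U(0,0)$.

\begin{prop}\label{prop:exist}
Assume \HH, and let $\nu$ be a compactly supported probability measure on $\R^n$. There is a solution $u$ of \eqref{eq:HJ} with bounded gradient such that $\nu_u=\nu$ and
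\begin{equation}\label{eq:shift}
u(x+z,t+h)-u(x,t)\le\max_{P\in\supp\nu}\big(P\cdot z-\oH(P)h\big)\qquad\text{for }z\in\Z^n,\ h\in\R .
\end{equation}
If $H$ is independent of $x$, then \eqref{eq:shift} holds for all $z\in\R^n$.
\end{prop}

\begin{proof}
In Steps 1--3 we suppose that $\nu=\sum_{i=1}^N\nu_i\delta_{P^i}$, with distinct $P^i$ and all $\nu_i>0$.

{\bf Step 1: a finite-dimensional family.} For $\alpha\in\R^N$ and $\gamma>0$, set
\[
S^\alpha_\gamma=-\frac1\gamma\log\sum_{i=1}^Ne^{-\gamma(\ell_{P^i}+\alpha_i)}\quad\text{on }\R^n\times\R .
\]
Let $\langle\cdot\rangle$ denote the average over $i$ with weights proportional to the terms of this sum. Then $S=S^\alpha_\gamma$ satisfies $DS=\langle D\ell_{P^i}\rangle$ and
\[
S_s+\Delta S-H(x,DS)=\big\langle H(x,D\ell_{P^i})\big\rangle-H(x,DS)-\gamma\big\langle|D\ell_{P^i}-DS|^2\big\rangle .
\]
Choose $0<a\le A$ with $2aI\le D^2_pH\le2AI$ on a ball containing the ranges of all $D\ell_{P^i}$. The right side is nonnegative for $\gamma=a$ and nonpositive for $\gamma=A$. So, in the original time variable, $S^\alpha_a$ is a subsolution and $S^\alpha_A$ is a supersolution. Also $S^\alpha_a\le S^\alpha_A$.

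By Lemma \ref{lem:reg}\,(iii), we can solve \eqref{eq:rev} for $s\le T$ with data $S^\alpha_A(\cdot,T)$, and the gradients are bounded uniformly in $T$ and $\alpha$. By comparison, these solutions lie between $S^\alpha_a$ and $S^\alpha_A$ and are nonincreasing in $T$. Their limit $U^\alpha$ is an entire solution with bounded gradient, and
\begin{equation}\label{eq:sandwich}
\min_i(\ell_{P^i}+\alpha_i)-\frac{\log N}a\le S^\alpha_a\le U^\alpha\le\min_i(\ell_{P^i}+\alpha_i).
\end{equation}
Comparison also gives
\begin{equation}\label{eq:contract}
U^{\alpha'}-U^\alpha\le\max_i(\alpha_i'-\alpha_i).
\end{equation}
By construction, $U^\alpha(x+z,s-h)=U^{\alpha'}(x,s)$ with $\alpha'_i=\alpha_i+P^i\cdot z-\oH(P^i)h$. This holds for $z\in\Z^n$, and for $z\in\R^n$ if $H$ is independent of $x$. Hence each $U^\alpha$ satisfies \eqref{eq:shift}.

{\bf Step 2: the measure of $U^\alpha$.} Let $X$ be the minimizing process of $U^\alpha$. By Theorem \ref{thm:main}\,(i), almost surely,
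\begin{equation}\label{eq:slopes}
\ell_{P^i}(X_s,s)/s\to\oH(P^i)-P^i\cdot v_\infty\ge-\oL(v_\infty),
\end{equation}
with equality exactly when $P^i=P_\infty$. By \eqref{eq:action} and \eqref{eq:sandwich}, equality holds for some $i$. So $\nu_{U^\alpha}=\sum_i\nu^\alpha_i\delta_{P^i}$ for some weights $\nu^\alpha_i$. These are continuous in $\alpha$, by \eqref{eq:contract} and Lemma \ref{lem:cont}.

On the event $P_\infty=P^i$, \eqref{eq:slopes} shows that $(\ell_{P^k}-\ell_{P^i})(X_s,s)\to+\infty$ for $k\ne i$. Then \eqref{eq:sandwich} gives $(U^{\alpha'}-\ell_{P^i})(X_s,s)\to\alpha_i'$ for every $\alpha'$. Apply \eqref{eq:energy} to the bounded function $\psi=U^{\alpha'}-U^\alpha$ and let $T\to\infty$. We obtain
\begin{equation}\label{eq:super}
U^{\alpha'}(0,0)-U^\alpha(0,0)\le\sum_i\nu_i^\alpha(\alpha_i'-\alpha_i).
\end{equation}

{\bf Step 3: the choice of $\alpha$.} Let $\Phi(\alpha)=U^\alpha(0,0)-\sum_i\nu_i\alpha_i$. By \eqref{eq:contract}, $\Phi$ is continuous and is unchanged when one constant is added to all $\alpha_i$. By \eqref{eq:sandwich}, $\Phi(\alpha)\le-\sum_i\nu_i(\alpha_i-\min_k\alpha_k)$. Hence $\Phi$ has a maximum point $\alpha^*$. For $e\in\R^N$ and $\varepsilon>0$, use \eqref{eq:super} with $\alpha=\alpha^*+\varepsilon e$ and $\alpha'=\alpha^*$:
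\[
0\le\Phi(\alpha^*)-\Phi(\alpha^*+\varepsilon e)\le\varepsilon\sum_i\big(\nu_i-\nu_i^{\alpha^*+\varepsilon e}\big)e_i .
\]
Divide by $\varepsilon$ and let $\varepsilon\to0$. Since $e$ is arbitrary, $\nu^{\alpha^*}_i=\nu_i$ for all $i$.

{\bf Step 4: general measures.} Approximate $\nu$ weakly by finitely supported measures in $\cP(\supp\nu)$. Let $u_k$ be the corresponding solutions, normalized by $u_k(0,0)=0$. By \eqref{eq:shift}, $|\partial_tu_k|\le\max_{\supp\nu}|\oH|$, so $Du_k$ is bounded uniformly in $k$ by Lemma \ref{lem:reg}\,(ii). A subsequence converges to an entire solution $u$ satisfying \eqref{eq:shift}, and $\nu_u=\nu$ by Lemma \ref{lem:cont}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Part (i) was proved in Section \ref{sec:local}.

{\bf Part (ii).} Propositions \ref{prop:unique} and \ref{prop:exist} give the bijection. They also show that each $u\in\cS$ is the restriction of an entire solution satisfying \eqref{eq:shift} with $\nu=\nu_u$. The extension is unique by comparison. By \eqref{eq:shift} and Lemma \ref{lem:reg}\,(ii), the preimage of $\cP(K)$ lies in some $\cS_M$. It is closed by Lemma \ref{lem:cont}, hence compact. A continuous bijection from a compact space onto $\cP(K)$ has a continuous inverse.

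{\bf Part (iii).} For sufficiency, apply \eqref{eq:shift} to $(z,h)$ and to $(-z,-h)$. Conversely, suppose $u(x+z,t+h)\equiv u(x,t)+\beta$. Then $w=U-\ell_{P_\infty}$ satisfies
\[
w(y+z,s-h)=w(y,s)+\beta',\qquad\beta'=\beta-P_\infty\cdot z+\oH(P_\infty)h .
\]
Iterate this identity $k_j=\lfloor\sqrt{\tau_j}\rfloor$ times from $(-sv_\infty,s)$, where $s$ is the midpoint of $[s_j,s_{j+1}]$. For large $j$, the final time is still in this interval. So \eqref{eq:local} gives $k_j|\beta'|\le CY_j$, with $C$ depending also on $z$ and $h$. By \eqref{eq:Y}, $\E|\beta'|\le Cj/k_j\to0$. Thus $\beta'=0$ almost surely, and the claim follows from the continuity of $\oH$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:stationary} and Corollary \ref{cor:CL}}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
If $u$ solves \eqref{eq:E} and $u(0)=0$, then $u-ct\in\cS$ by Lemma \ref{lem:reg}\,(ii). Apply Theorem \ref{thm:main}\,(iii) with $z=0$, $\beta=-ch$ and arbitrary $h$. It shows that an element of $\cS$ has this form exactly when its measure is supported in $\{\oH=c\}$. This set is compact by Lemma \ref{lem:cell}, so Theorem \ref{thm:main}\,(ii) concludes the proof.
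\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CL}]
Let $K\subset B_R(0)$. Only the values of $H$ on this ball matter, so we may replace $H$ by $\zeta(p)H(p)+k\,g(|p|)$. Here $\zeta$ is a smooth compactly supported function equal to $1$ on $B_{R+1}(0)$, and $g$ is smooth and convex, with $g=0$ on $[0,R]$ and $g''=1$ on $[R+1,\infty)$. For large $k$, the new Hamiltonian satisfies \HH.

We have $\oH=H$ and $\mu_P=dx\otimes\delta_P$. If $Du\in K$, then $P_\infty\in K$ by Theorem \ref{thm:main}\,(i) with $\phi=\operatorname{dist}(p,K)$. If $\supp\nu_u\subset K$, then \eqref{eq:shift} gives $Du\cdot z\le\max_{P\in K}P\cdot z$ for all $z\in\R^n$, so $Du\in K$ at all times. The first assertion now follows from Theorem \ref{thm:main}\,(ii).

For the second, each entire solution $\rho$ of \eqref{eq:CL} equals $u_x$ for a unique solution $u$ of \eqref{eq:HJ} with $H=f$ and $u(0,0)=0$. It is the primitive of the closed form $\rho\,dx+(\rho_x-f(\rho))\,dt$. By Lemma \ref{lem:reg} and forward uniqueness, locally uniform convergence of the functions $\rho$ is equivalent to convergence of their primitives in $\cS$.
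\end{proof}

\appendix
\section{Gradient bounds and heat kernel bounds}

\subsection{Gradient bounds}
The following facts are standard; part (ii) is Bernstein's method, as in \cite{Li}.

\begin{lem}\label{lem:reg}
Assume \HH. In (i) and (ii), let $u$ be a classical solution of the equation in \eqref{eq:HJ} on $\R^n\times(-\infty,T]$.
\begin{itemize}
\item[(i)] If $|Du|\le M$, each derivative of $u$ of positive order is bounded in terms of $H$, $M$ and the order.
\item[(ii)] If $|u_t|\le M$, then $|Du|\le C(H,M)$.
\item[(iii)] Let $g$ be smooth, with bounded derivatives of every positive order. The Cauchy problem with data $g$ has a global smooth solution, whose Lipschitz constant depends only on $H$, $\|Dg\|_\infty$ and $\|D^2g\|_\infty$. Comparison holds between classical Lipschitz subsolutions and supersolutions.
\end{itemize}
\end{lem}

\begin{proof}
Classical solutions are smooth by interior regularity.

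{\bf Part (i).} Testing the equation against a fixed bump function in $x$ bounds the oscillation of $u$ on unit cylinders. Since $u_t-\Delta u$ is bounded, interior $L^q$ and Schauder estimates give the claim.

{\bf Part (ii).} Let $\omega=|Du|^2$, so that
\[
\omega_t-\Delta\omega+D_pH\cdot D\omega+2|D^2u|^2+2D_xH\cdot Du=0 .
\]
Given $(x_0,t_0)$, take a smooth cutoff $0\le\zeta\le1$ which equals $1$ at that point and vanishes near the parabolic boundary of $B_1(x_0)\times(t_0-1,t_0]$. Fix an integer $k$ with $4/k<m-1$. Suppose that the maximum of $\zeta^k\omega$ on this cylinder exceeds $1$. At a maximum point,
\[
|Du|>1,\qquad\zeta^{-2}\le|Du|^{4/k},\qquad|D\omega|\le C\omega/\zeta,\qquad\omega_t-\Delta\omega\ge-C\omega/\zeta^2 .
\]
By $(\mathcal H_2)$, we get $|D^2u|^2\le C|Du|^{m+1+4/k}$ there. On the other hand, $n|D^2u|^2\ge(u_t+H)^2\ge c|Du|^{2m}-C$. This bounds $|Du|$ at the maximum point, and hence bounds $\omega(x_0,t_0)$.

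{\bf Part (iii).} The difference of a subsolution and a supersolution has linear growth and satisfies a linear parabolic inequality with bounded drift. This gives comparison. A smooth solution with bounded derivatives exists for a short time. The maximum principle for $u_t$ gives $|u_t|\le\|\Delta g-H(x,Dg)\|_\infty$. The argument of (ii), with a cutoff in $x$ only, then bounds $Du$; a maximum at the initial time is controlled by $\|Dg\|_\infty$. These bounds allow the solution to be continued for all times.
\end{proof}

\subsection{Heat kernel bounds}
We use the global Gaussian estimate of Norris, in the special case of a smooth periodic drift.

\begin{thm}[\cite{No}]
Let $b$ be a smooth $\Z^n$-periodic vector field. Let $\sigma$ be the invariant probability measure of $\Delta+b\cdot D$ on $\T^n$, and $\bar b=\int b\,d\sigma$. There is $\Lambda\ge1$ such that the transition density of this operator on $\R^n$ satisfies
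\begin{equation}\label{eq:Gauss}
\frac1{\Lambda\tau^{n/2}}\exp\Big(-\frac{\Lambda|y-x-\tau\bar b|^2}{\tau}\Big)\le\Gamma(\tau,x,y)\le\frac{\Lambda}{\tau^{n/2}}\exp\Big(-\frac{|y-x-\tau\bar b|^2}{\Lambda\tau}\Big)
\end{equation}
for all $\tau>0$ and $x,y\in\R^n$. The constant $\Lambda$ can be chosen uniformly for $b$ in a bounded subset of $C^\infty(\T^n;\R^n)$.
\end{thm}

We write $\Gamma_P$ for the density when $b=b_P$. By Lemma \ref{lem:cell}, in this case $\bar b=-D\oH(P)$, and $\Lambda$ is uniform for $P$ in compact sets.

\end{document}
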